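\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Def}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\xx}{\mathbf{x}}

\begin{document}

\title{Small tournaments with Sch\"utte's property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the least order $f(k)$ of a tournament in which any $k$ vertices are all beaten by some other vertex. Erd\H{o}s proved in 1963, using a uniformly random tournament, that $f(k)=O(k^22^k)$. We show that this is not the right order of magnitude, by proving that $f(k)\leq k^{5/3+o(1)}2^k$. The tournaments are obtained by sampling affine subspaces from a large random structure with an extension property. Moreover, for $m\geq k^{5/3+\varepsilon}$, we determine up to a constant factor the least order of a tournament in which any $k$ vertices are beaten by $m$ common vertices.
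\end{abstract}

\maketitle

\section{Introduction}

How many players must a round-robin tournament have if, for any $k$ of them, there is another one who beats them all? And can a carefully designed tournament do substantially better than one whose games are decided by tossing coins? Tournaments of this kind are said to have \emph{Sch\"utte's property} $S_k$, and their least order is denoted by $f(k)$. The first question goes back to Kurt Sch\"utte, who had used directed graphs to build finite models of first-order sentences (see his account in~\cite{schutte}). In one of the best known applications of the probabilistic method, Erd\H{o}s~\cite{erdos} proved in 1963 that $f(k)$ is finite. Two years later, Esther and George Szekeres~\cite{szekeres} improved his lower bound. Together, these results give
\begin{equation}\label{eq:old}
(k+2)2^{k-1}-1\leq f(k)\leq(\ln 2+o(1))\,k^22^k.
\end{equation}
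Erd\H{o}s and Moser~\cite{moser} showed that almost all tournaments satisfy stronger conditions, in which both wins and losses are prescribed. These are the `extension axioms' familiar from the zero-one law of first-order logic~\cite{fagin}. Explicit tournaments with property $S_k$, of order about $k^24^k$, were given by Graham and Spencer~\cite{graham}.

Estimating $f(k)$ is Problem 902 in the collection of Erd\H{o}s problems~\cite{bloom}. To the best of our knowledge, the order of magnitude of neither side of~\eqref{eq:old} has been improved since; the recent paper~\cite{jeffries} records these as the best known bounds and raises again the problem of improving them. In particular, it has remained open whether the bound given by the random tournament is optimal up to a constant factor.

Here we answer that question in the negative. Let $f(k,m)$ be the least order of a tournament in which any $k$ vertices are beaten by at least $m$ common vertices. Our main results are:
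\begin{itemize}
\item the upper bound $f(k)\leq k^{5/3+o(1)}2^k$, and
\item the estimate $f(k,m)=\Theta_\varepsilon(m2^k)$ for all $m\geq k^{5/3+\varepsilon}$, which the classical argument gives only for $m=\Omega(k^2)$.
\end{itemize}
We do not determine the order of magnitude of $f(k)$: the ratio between the upper and lower bounds is reduced from $O(k)$ to $k^{2/3+o(1)}$.

We proceed as follows. In \S\ref{s:classical} we fix notation and recall the classical arguments. In \S\ref{s:structure} we study a large random structure: it is defined in \S\ref{ss:def}, its degenerate tuples are treated in \S\ref{ss:regular}, and an extension property for the other tuples is proved in \S\ref{ss:extension}. In \S\ref{s:bound} we extract a small tournament from this structure and prove the main theorem. In \S\ref{s:further} we derive a consequence for domination numbers, and \S\ref{s:final} contains some comments and open questions.

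Background on tournaments may be found in~\cite{moon}, and on their domination numbers in~\cite{reid}; Erd\H{o}s's proof is presented in the first chapter of~\cite{alon}. The only outside result needed for our main theorem is Chernoff's inequality.

\section{Sch\"utte's property in uniformly random tournaments}\label{s:classical}

We write $[n]=\{1,\ldots,n\}$, and $\log$ is the logarithm in base $2$. A vertex \emph{dominates} a set of vertices if it beats each of them. Following~\cite{szekeres}, we consider tournaments with more than $k$ vertices in which every $k$-set is dominated by at least $m$ vertices, and we say that they have property $S_{k,m}$. Their least order is $f(k,m)$. Thus $f(k)=f(k,1)$, and $f(k,m)$ is nondecreasing in $m$.

We will use Chernoff's inequality in the following form (see~\cite[Thm.~2.3]{mcdiarmid}): \emph{if $X$ is a sum of independent random variables with values in $[0,B]$ and $\mathbb{E}X\geq\mu$, then}
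\begin{equation}\label{eq:chernoff}
\Pr(X<\mu/2)\leq\exp(-\mu/(8B)).
\end{equation}

The two arguments of~\cite{erdos} extend at once to every $m$.

\begin{Lem}\label{l:classical}
For all $k,m\geq1$, $f(k,m)\geq(m+1)2^k-1$. If $m\geq k^2$, then $f(k,m)\leq64m2^k$.
\end{Lem}

\begin{proof}
In a tournament with property $S_{k,m}$, choose $k$ vertices successively, each of minimum in-degree in the subtournament formed by the vertices that dominate those already chosen. If these subtournaments have orders $N_0,\ldots,N_k$, then $N_{j+1}+1\leq(N_j+1)/2$ and $N_k\geq m$. This gives the lower bound.

Now let $m\geq k^2$ and take a uniformly random tournament of order $N=64m2^k$. The expected number of vertices dominating a given $k$-set is at least $63m$. By~\eqref{eq:chernoff}, there are fewer than $m$ of them with probability at most $e^{-7m}$. The number of $k$-sets is at most $\exp(k^2\ln2+k\ln64+k\ln m)\leq e^{6m}$, so property $S_{k,m}$ holds with positive probability.
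\end{proof}

The threshold $k^2$ in this proof is the logarithm of the number of $k$-sets. Our plan is to arrange that, for most $k$-sets, the existence of a dominating vertex depends on only $k^{5/3+o(1)}$ bits of information about the set. Each of the other $k$-sets will be dominated, with probability much larger than $2^{-k}$, by auxiliary vertices of one of two kinds, called \emph{guards} and \emph{reserve vertices}.

\section{A random structure with an extension property}\label{s:structure}

Fix an integer $h\geq2$, and let $k$ be sufficiently large in terms of $h$. Asymptotic notation refers to $k\to\infty$, implied constants may depend on $h$, and `almost surely' means with probability tending to $1$. Set
\begin{gather*}
R=\lceil k^{1/(3h)}\rceil,\qquad L=R^{h-1},\qquad t=R^{2h+1},\qquad\rho=R^{h+3},\\
\delta=\frac{3\ln k}{k},\qquad\gamma=8^{-h-1},\qquad\eta_j=\frac{R^j}{t}\quad(j\in[h]).
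\end{gather*}
Notice that $k\leq Lt=R^{3h}\leq2k$, $t=o(k)$, $\log k=o(R)$, $\eta_j=o(1)$, and $k(\delta L)^2=o(1)$.

\subsection{Points and guards}\label{ss:def}

The structure is divided into \emph{sorts}, each of which has a \emph{group}, a \emph{start} and a \emph{level}:
\begin{itemize}
\item for each $(i,a)\in[t]\times[h]$, there is a \emph{main sort} of group $i$, start $a$ and level $1$;
\item for each $\lambda\in[L]$, there is a \emph{reserve sort} of group $0$, start $h$ and level $\lambda$.
\end{itemize}

To each sort, say of start $a$ and level $\lambda$, we attach a rooted tree. The nodes other than the root have \emph{depths} $a,a+1,\ldots,h+1$, the children of the root having depth $a$. For $a\leq j\leq h$, each parent of nodes of depth $j$ has $2^{\lambda R^{j+1}}$ children. Each node of depth $h$ has $2^{\lambda Rt}$ children, which are the leaves and are called \emph{cells}. Nodes inherit the sort, group and level of their tree. Thus the tree has $2^{O(\lambda R^{j+1})}$ nodes of depth $j\leq h$, and $2^{O(\lambda Rt)}$ cells.

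Let $V_{i,j}=\F^{\rho}$ for $i\in[t]$ and $j\in[h]$. Let $V_{0,h}=\F^{2k}$, and $V_{0,j}=0$ for $j<h$. Put
\[
V_i=\bigoplus_{j=1}^hV_{i,j},\qquad V=\bigoplus_{i=0}^tV_i,
\]
with the standard dot product. A \emph{point} is a pair $(c,\xi)$, where $c$ is a cell and $\xi\in V$. Its sort and level are those of $c$.

Besides the points, for each $(i,j)\in[t]\times[h]$ there are $2^k$ \emph{guards} of \emph{target} $i$ and \emph{depth} $j$. All guards have level $3L$. The \emph{advantage} of such a guard $z$ over a sort $\theta$ is
\[
\alpha(z,\theta)=
\begin{cases}
\frac14\mathbf{1}[i'=i]+\eta_j\mathbf{1}[a=j+1]&\text{if $\theta$ is the main sort $(i',a)$},\\
-\delta(3L-\lambda)&\text{if $\theta$ is the reserve sort of level $\lambda$}.
\end{cases}
\]
We set $q(z,\theta)=(1-\alpha(z,\theta))/2$, which lies in $[\frac13,\frac23]$.

Now we make the following random choices, all of them independent.
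\begin{enumerate}
\item Each node $v$ of group $i$ and depth $j\leq h$ receives a uniform vector $\psi(v)\in V_{i,j}$. We put $\psi=0$ on roots and cells, and let $\varphi(v)$ be the sum of $\psi$ along the path from the root to $v$. In particular, a cell $c$ of group $i$ has $\varphi(c)\in V_i$, and $\varphi(c)$ depends only on the parent of $c$.

\item For each unordered pair of distinct cells $c,c'$, we choose $T(c,c'),T(c',c)\in\F$ uniformly subject to $T(c,c')+T(c',c)=1$. The point $(c,\xi)$ \emph{beats} the point $(c',\xi')$ iff $c\neq c'$ and
\begin{equation}\label{eq:arc}
T(c,c')+\xi\cdot\varphi(c')+\xi'\cdot\varphi(c)=0.
\end{equation}
Of two points with distinct cells, exactly one beats the other.

\item The arcs between guards form a uniformly random tournament.

\item A guard $z$ of depth $j$ is \emph{frozen} at each node of depth $j$ with probability $\eta_j$. If it is frozen at $v$, a single coin decides whether $z$ beats all the cells below $v$ or loses to all of them. Every other cell has its own coin. In sort $\theta$, each coin makes $z$ lose with probability $q(z,\theta)$. A guard beats or loses to a point according as it beats or loses to its cell.
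\end{enumerate}

Rule~\eqref{eq:arc} is a linear version of the construction by valuation functions, which was used in~\cite{hkn,hjks} to extend partial automorphisms.

A \emph{configuration} is a pair $(\xx,Z)$, where $\xx=(x_1,\ldots,x_s)$ is a sequence of points (possibly empty, and possibly with repetitions), $Z$ is a set of guards, and $s+|Z|\leq k$. We always write $x_r=(c_r,\xi_r)$. A point or a guard \emph{dominates} the configuration if it beats every $x_r$ and every member of $Z$. There are $2^{O(kR)}$ cells and $\dim V=O(kR^4)=o(k^2)$, so there are at most $2^{k^3}$ configurations.

\subsection{Regular and irregular sequences}\label{ss:regular}

For a set $C$ of cells and $j\in[h]$, let
\[
\ex_j(C)=\sum_{v\text{ of depth }j}\max\bigl(0,\,|\{c\in C:c\text{ is below }v\}|-1\bigr).
\]
For any ordering of $C$, this is the number of cells that share an ancestor of depth $j$ with an earlier cell.

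\begin{Def}\emph{Let $\xx$ be a sequence of $s\leq k$ points, and let $C=\{c_1,\ldots,c_s\}$. We call $\xx$ \emph{regular} if:
\begin{itemize}
\item[(R1)] $s-|C|\leq R^h$;
\item[(R2)] $\ex_j(C)\leq tR^{h-j}$ for each $j\in[h]$;
\item[(R3)] for each $j\in[h-1]$, at most $tR^{h-j}$ cells of $C$ lie in main sorts of start $j+1$;
\item[(R4)] for each $i\in[t]$, at most $R^h$ cells of $C$ have group $i$.
\end{itemize}
We call $\xx$ \emph{light} if the levels of $x_1,\ldots,x_s$ add up to at most $4k$.}
\end{Def}

Neither notion depends on the random choices, and both pass to subsequences. The guards take care of the irregular sequences.

\begin{Lem}\label{l:guards}
Almost surely, every configuration $(\xx,Z)$ with $\xx$ irregular is dominated by at least $k^2$ guards.
\end{Lem}

\begin{proof}
Fix the configuration, and let $z\notin Z$ be a guard of target $i$ and depth $j$. Suppose that a node of depth $j$ and sort $\theta$ has $g\geq1$ cells of $C$ below it, and put $p=1-q(z,\theta)\leq\frac23$. By Jensen's inequality, $z$ beats these $g$ cells with probability
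\[
\eta_jp+(1-\eta_j)p^g\geq p^g(1-\eta_j+\eta_j/p)^{g-1}\geq p^g(1+\eta_j/2)^{g-1}.
\]
Hence, writing $\theta(c)$ for the sort of $c$, the probability that $z$ dominates $(\xx,Z)$ is at least
\begin{equation}\label{eq:guard}
2^{-k}\cdot2^{s-|C|}\cdot(1+\eta_j/2)^{\ex_j(C)}\cdot\prod_{c\in C}\bigl(1+\alpha(z,\theta(c))\bigr).
\end{equation}
The cells of reserve sorts contribute at least $(1-3\delta L)^k\geq e^{-10L\ln k}=e^{-o(R^h)}$ to the last product, and each cell of a main sort contributes at least $1$.

Since $\eta_jtR^{h-j}=R^h$, the failure of any of (R1)--(R4) provides, for a suitable pair $(i,j)$, a factor of at least $\exp(R^h/5)$ in~\eqref{eq:guard}. Indeed, the four cases give respectively
\[
2^{R^h},\qquad(1+\eta_j/2)^{R^h/\eta_j},\qquad(1+\eta_j)^{R^h/\eta_j},\qquad(5/4)^{R^h}.
\]
For this pair $(i,j)$, there are at least $2^{k-1}$ guards outside $Z$. They dominate $(\xx,Z)$ independently, each with probability at least $2^{-k}\exp(R^h/6)$. As $\exp(R^h/6)$ grows faster than any power of $k$, the result follows from~\eqref{eq:chernoff} and a union bound over the configurations.
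\end{proof}

For regular sequences, the vectors $\varphi(c_r)$ are close to being linearly independent.

\begin{Lem}\label{l:rank}
Almost surely, for every regular light sequence $\xx$ of length $s$, the span of $\varphi(c_1),\ldots,\varphi(c_s)$ has dimension at least $s-(h+3)t$.
\end{Lem}

\begin{proof}
Order the set $C$ of cells of $\xx$. For $c\in C$, let $v(c)$ be the first node after the root on the path to $c$ that is not on the path to an earlier cell, and let $j(c)$ be its depth. By (R2), at most $t$ cells have $j(c)=h+1$. We discard them.

For each remaining cell we define a vector $w(c)$ in the span under consideration. If $v(c)$ is a child of the root, let $w(c)=\varphi(c)$. Otherwise, choose an earlier cell $c'$ below the parent of $v(c)$, let $v'(c)$ be its ancestor of depth $j(c)$, and put $w(c)=\varphi(c)+\varphi(c')$. If $c$ has group $i$, then $w(c)\in\bigoplus_{j\geq j(c)}V_{i,j}$. Its component in $V_{i,j(c)}$, which we call the \emph{leading vector} of $c$, is $\psi(v(c))$ in the first case and $\psi(v(c))+\psi(v'(c))$ in the second.

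Divide these cells into $h+1$ lists: for each $j\in[h]$, the cells of main sorts with $j(c)=j$; and the cells of reserve sorts. In each list, discard the cells whose leading vector is in the span of the earlier leading vectors of that list. The vectors $w(c)$ of the surviving cells are linearly independent, as one sees by considering the least $j(c)$ that occurs in a linear relation. By (R1), $|C|\geq s-t$. So it suffices to show that, almost surely, no list ever loses $t$ or more cells.

The leading vectors of a list are determined by its \emph{pattern}, that is, the sequence of its nodes $v(c)$ or pairs $(v(c),v'(c))$. Patterns do not depend on the random choices. The node $v(c)$ differs from $v'(c)$ and from all nodes in earlier entries. Therefore, for a fixed pattern, each leading vector is uniform in its space $V_{i,j}$ conditionally on the earlier ones.

Consider the $j$-th main list. It has at most $2tR^{h-j+1}$ entries. For $j=1$ this holds because $k\leq tR^h$. For $j\geq2$, the entries of the first kind are bounded by (R3) and those of the second kind by (R2), both applied to $j-1$. Each entry may be chosen in $2^{O(R^{j+1})}$ ways, so there are $2^{O(tR^{h+2})}=2^{o(t\rho)}$ possible patterns. By (R4), each cell is discarded with conditional probability at most $2^{R^h-\rho}\leq2^{-\rho/2}$. Thus a fixed pattern loses $t$ or more cells with probability at most $2^{k-t\rho/2}$. Since $k=o(t\rho)$, the union bound applies.

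For the reserve list, lightness leaves $2^{O(kR^{h+1})}=2^{o(kt)}$ possible patterns. Each cell is discarded with conditional probability at most $2^{k-2k}$, so a fixed pattern loses $t$ or more cells with probability at most $2^{k-kt}$. The union bound applies again.
\end{proof}

\subsection{The extension property}\label{ss:extension}

Points with a common cell impose conditions on a dominating point that do not involve $T$. We need to record the depths at which these conditions arise.

Given $\xx$, let $K\subseteq\F^s$ be the subspace spanned by the indicator vectors of the pairs $\{r,r'\}$ with $r\neq r'$ and $c_r=c_{r'}$. Then $\dim K=s-|C|$, and $K^\perp$ consists of the vectors whose $r$-th coordinate depends only on $c_r$. For $u\in\F^s$, write $\xi_u=\sum_ru_r\xi_r$. Given also a group $i$, define for $0\leq j\leq h$
\[
K_j=\{u\in K:\text{the component of $\xi_u$ in $V_{i,j'}$ is zero for all $j'>j$}\},\qquad p_j=\dim K_j.
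\]
Thus $K_0\subseteq\cdots\subseteq K_h=K$. A sort of group $i$ and start $a$ is \emph{admissible} for $\xx$ if $p_j\leq2R^j$ whenever $a\leq j\leq h$. By (R1), all sorts of start $h$, and in particular all reserve sorts, are admissible for every regular sequence.

\begin{Lem}\label{l:extension}
Almost surely, the following holds. Let $(\xx,Z)$ be a configuration with $\xx$ regular and light. Let $\theta$ be a sort of start $a$ and level $\lambda$ that is admissible for $\xx$, and suppose that $|Z|\leq\lambda t$. Then the proportion of points of sort $\theta$ that dominate $(\xx,Z)$ is at least
\[
\gamma\,2^{p_{a-1}-s}\prod_{z\in Z}q(z,\theta),
\]
where $p_{a-1}$ refers to the group of $\theta$.
\end{Lem}

\begin{proof}
Fix $\xx$, $Z$ and $\theta$, let $i$ be the group of $\theta$, and abbreviate $q_z=q(z,\theta)$ and $\pi=\prod_{z\in Z}q_z$. Condition on the values of $\psi$ at the ancestors of $c_1,\ldots,c_s$. This determines the space
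\[
D=\Bigl\{u\in\F^s:\sum_ru_r\varphi(c_r)=0\Bigr\}\supseteq K.
\]
By Lemma~\ref{l:rank}, we only need to consider outcomes for which $d=\dim D\leq(h+3)t$.

For a cell $c\notin C$ of sort $\theta$, put
\[
b(c)=\bigl(T(c,c_r)+\xi_r\cdot\varphi(c)\bigr)_{r\leq s}.
\]
Call $c$ \emph{successful} if $b(c)\in D^\perp$ and $c$ beats all members of $Z$. The linear map $\xi\mapsto(\xi\cdot\varphi(c_r))_r$ has image $D^\perp$. So, by~\eqref{eq:arc}, a proportion $2^{d-s}$ of the points over a successful cell dominate $(\xx,Z)$. It is therefore enough to show that the proportion of successful cells is at least $\gamma2^{p_{a-1}-d}\pi$.

We expose the tree of $\theta$ one depth at a time, declaring some nodes \emph{live} and assigning to each node $v$ other than the root a weight $X_v$. Nodes that are not live have weight $0$. The root is live. Its children that are ancestors of some $c_r$ are \emph{excluded} and are not live, and no child of a node that is not live is live. In the two cases below, $v$ is a child of a live node $v^-$ and is not excluded, and probabilities are conditional on the earlier depths.

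\begin{enumerate}
\item Suppose that $v$ has depth $j\leq h$. Expose $\psi(v)$, the set $F_v$ of members of $Z$ that are frozen at $v$, and their coins at $v$. Declare $v$ live if
\begin{itemize}
\item[(a)] $\xi_u\cdot\varphi(v)=0$ for all $u\in K_j$, and
\item[(b)] $|F_v|\leq2\lambda R^j$ and all members of $F_v$ lose to the cells below $v$.
\end{itemize}
In that case, put
\[
X_v=2^{p_j-p_{j-1}}\prod_{z\in F_v}q_z^{-1}.
\]
The functional $u\mapsto\xi_u\cdot\varphi(v^-)$ vanishes on $K_{j-1}$, either by (a) for $v^-$ or because $v^-$ is the root. The map sending $u\in K_j$ to the component of $\xi_u$ in $V_{i,j}$ has kernel $K_{j-1}$. Hence $u\mapsto\xi_u\cdot\psi(v)$ is uniform among the functionals on $K_j$ that vanish on $K_{j-1}$, and (a) has probability exactly $2^{-(p_j-p_{j-1})}$. It follows that
\[
\mathbb{E}X_v=\Pr(|F_v|\leq2\lambda R^j)\geq\tfrac12,
\]
by Markov's inequality, since $\mathbb{E}|F_v|\leq\eta_j|Z|\leq\lambda R^j$. By admissibility, $X_v\leq2^{2R^j}3^{2\lambda R^j}\leq2^{6\lambda R^j}$.

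\item Suppose that $v$ is a cell, and let $F$ be the set of members of $Z$ that are frozen at some ancestor of $v$. All of them lose to $v$. By (a) for $v^-$, the vector $(\xi_r\cdot\varphi(v))_r$ is in $K^\perp$. As $(T(v,c_r))_r$ is uniform in $K^\perp$, so is $b(v)$. Since $D^\perp\subseteq K^\perp$, the cell $v$ is successful with probability $2^{p_h-d}\prod_{z\in Z\setminus F}q_z$. Declare $v$ live if it is successful, and in that case put
\[
X_v=2^{d-p_h}\prod_{z\in Z\setminus F}q_z^{-1}.
\]
Then $\mathbb{E}X_v=1$ and $X_v\leq2^{(h+5)\lambda t}$.
\end{enumerate}

The weights of the children of a live node are conditionally independent, and at least half of these children are not excluded. Let $M$ be the number of children and $B$ the above bound on their weights. Then $M/B$ equals $2^{\lambda R^j(R-6)}$ in the first case and $2^{\lambda t(R-h-5)}$ in the second. By~\eqref{eq:chernoff} with $\mu=M/4$, the average weight of the children is less than $\frac18$ with probability at most $\exp(-M/(32B))\leq\exp(-2^R)$. There are only $2^{O(k^3)}$ choices of a configuration, a sort and a node. So, almost surely, all these averages are at least $\frac18$.

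In that event, induction from the leaves shows that the product of the weights along the path to a uniformly chosen cell has mean at least $8^{-h-1}=\gamma$. This product is $0$ unless the cell is live. A guard is frozen at no more than one node of a path, so for a live cell the product telescopes to $2^{d-p_{a-1}}/\pi$. Hence the proportion of live cells is at least $\gamma2^{p_{a-1}-d}\pi$, and all of them are successful.
\end{proof}

\section{An upper bound for Sch\"utte's problem}\label{s:bound}

We can now turn to the main result.

\begin{Thm}\label{t:main}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, for all positive integers $k$ and $m\geq k^{5/3+\varepsilon}$,
\[
(m+1)2^k-1\leq f(k,m)\leq C_\varepsilon\,m2^k.
\]
In particular, $f(k)\leq k^{5/3+o(1)}2^k$.
\end{Thm}

Lemma~\ref{l:classical} gives the lower bound, and also the upper bound when $m\geq k^2$. It covers any bounded range of $k$ as well, because $f(k,m)\leq f(k,k^2m)\leq64k^2m2^k$. So we fix an integer $h\geq2$ with $2/h<\varepsilon$, and we may assume that $k$ is large and that
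\begin{equation}\label{eq:m}
R^{5h+6}\leq m\leq k^2.
\end{equation}
Fix an outcome of the random choices in \S\ref{ss:def} for which the conclusions of Lemmas~\ref{l:guards}, \ref{l:rank} and~\ref{l:extension} hold.

Call a configuration $(\xx,Z)$ \emph{tame} if $s+|Z|=k$, $|Z|\leq t$, and $\xx$ is regular and light. We will dominate all tame configurations with a small family of points, made of affine subspaces of dimension
\[
n=k-(h+5)t.
\]
Sampling subspaces instead of single points is a known device for covering arrays~\cite{das} and blocking sets~\cite{bishnoi}, where it improves on random points over larger fields. The directions of our subspaces come from the following lemma, which is the usual existence argument for rank condensers (cf.~\cite{forbes}).

\begin{Lem}\label{l:maps}
There are linear maps $E_1,\ldots,E_t\colon\F^n\to V$ such that, for every tame configuration, the map
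\[
A_i\colon\F^n\to\F^s,\qquad A_i(y)=\bigl(E_i(y)\cdot\varphi(c_r)\bigr)_{r\leq s},
\]
is injective for at least $t/2$ values of $i$.
\end{Lem}

\begin{proof}
Choose the $E_i$ uniformly and independently. In a tame configuration $s\geq k-t$, so the span of the $\varphi(c_r)$ has dimension at least $n+t$ by Lemma~\ref{l:rank}. For $y\neq0$ the vector $E_i(y)$ is uniform, and hence $\Pr(A_i(y)=0)\leq2^{-n-t}$. Thus $A_i$ fails to be injective with probability at most $2^{-t}$, and more than $t/2$ of the maps fail with probability at most $2^{t-t^2/2}$.

This event depends on the configuration only through the parents of $c_1,\ldots,c_s$. By lightness, they can be chosen in $2^{O(kR^{h+1})}$ ways. As $kR^{h+1}\leq R^{4h+1}=o(t^2)$, a union bound completes the proof.
\end{proof}

The next lemma is where the saving over $k^2$ takes place.

\begin{Lem}\label{l:sample}
There is an indexed family of $O(m2^k)$ points of main sorts such that every tame configuration is dominated by at least $m$ members of the family.
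\end{Lem}

\begin{proof}
The \emph{fibre} of a point $(c,\xi)$ of group $i\in[t]$ is the family of the $2^n$ points $(c,\xi+E_i(y))$, indexed by $y\in\F^n$. Let $H=\lceil32m/(\gamma t)\rceil$. In each main sort, choose $2^{k-n}H$ points uniformly and independently, and take the disjoint union of all their fibres. The resulting family has $thH2^k=O(m2^k)$ members.

Fix a tame configuration $(\xx,Z)$, and say that a point is a \emph{hit} if some member of its fibre dominates $(\xx,Z)$. Let $I$ be the set of $i\in[t]$ such that $A_i$ is injective and at most three members of $Z$ have target $i$. Since $|Z|\leq t$, Lemma~\ref{l:maps} gives $|I|\geq t/4$.

For $i\in I$, let $\theta_i$ be the admissible sort of group $i$ whose start $a$ is least. We claim that
\begin{equation}\label{eq:quarter}
2^{p_{a-1}}\prod_{z\in Z}\bigl(1-\alpha(z,\theta_i)\bigr)\geq\tfrac14.
\end{equation}
The guards of target $i$ contribute at least $(2/3)^3>\frac14$. If $a=1$, the other guards contribute $1$. If $a\geq2$, they contribute at least $(1-\eta_{a-1})^t\geq4^{-R^{a-1}}$, while $p_{a-1}>2R^{a-1}$ by the minimality of $a$. This proves~\eqref{eq:quarter}.

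By Lemma~\ref{l:extension} and~\eqref{eq:quarter}, a proportion at least $\gamma2^{-k}/4$ of the points of sort $\theta_i$ dominate $(\xx,Z)$. Each member of the fibre of a uniform point of this sort is itself uniform. Since $A_i$ is injective, \eqref{eq:arc} shows that at most one member of a fibre dominates $(\xx,Z)$. Therefore, the proportion of hits in $\theta_i$ is at least $\gamma2^{n-k}/4$. The expected number of hits among the points chosen in the sorts $\theta_i$, $i\in I$, is then at least $\gamma tH/16\geq2m$. By~\eqref{eq:chernoff},
\begin{equation}\label{eq:hits}
\Pr(\text{fewer than $m$ of these chosen points are hits})\leq e^{-m/4}.
\end{equation}

It remains to count the distinct events that occur in~\eqref{eq:hits}. For $i\in I$, let $U_i$ be the image of $A_i$, and define the linear map
\[
\sigma_i\colon V_i\to\F^s/U_i,\qquad\sigma_i(v)=(\xi_r\cdot v)_{r\leq s}+U_i.
\]
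By~\eqref{eq:arc}, a point $(c,\xi)$ of sort $\theta_i$ is a hit iff $c\notin\{c_1,\ldots,c_s\}$, $c$ beats all members of $Z$, and the vector $(T(c,c_r)+\xi\cdot\varphi(c_r))_{r\leq s}$ belongs to the coset $\sigma_i(\varphi(c))$. So the vectors $\xi_1,\ldots,\xi_s$ enter this condition only through $\sigma_i$, and the event in~\eqref{eq:hits} is determined by the following data:
\begin{itemize}
\item the sequence $c_1,\ldots,c_s$, which also determines the spaces $U_i$, and for which lightness leaves $2^{O(kRt)}$ possibilities;
\item the set $Z$, with $2^{O(kt)}$ possibilities;
\item the set $I$ and the sorts $\theta_i$, with at most $(h+1)^t$ possibilities;
\item the maps $\sigma_i$, $i\in I$. Each goes from a space of dimension $h\rho$ to one of dimension $s-n\leq(h+5)t$, so there are $2^{O(\rho t^2)}$ possibilities altogether.
\end{itemize}
Now $kRt\leq R^{5h+2}$ and $\rho t^2=R^{5h+5}$. By~\eqref{eq:m}, there are thus only $2^{o(m)}$ distinct events, and almost surely none of them occurs.
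\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We build a tournament with three kinds of vertices:
\begin{itemize}
\item the guards;
\item one \emph{main vertex} for each member of the family in Lemma~\ref{l:sample}, labelled by the corresponding point;
\item for each $\lambda\in[L]$, a set of $2^k$ \emph{reserve vertices} of level $\lambda$, labelled by independent uniform points of the reserve sort of level $\lambda$.
\end{itemize}
The number of vertices is $(th+L)2^k+O(m2^k)=O(m2^k)$, which is at most $2^{2k}$.

The arcs between reserve vertices are chosen independently of each other and of the labels: a vertex of level $\lambda$ beats one of level $\lambda'$ with probability $(1+\delta(\lambda'-\lambda))/2$. Two main vertices whose labels have the same cell are joined by an arbitrary arc. All other arcs are copied from the structure, each main or reserve vertex behaving as its label.

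For a set $S$ of $k$ vertices, let $Z$ be its set of guards, $\xx$ the sequence of labels of its other vertices, and $\xx^\circ$ the subsequence of labels of its main vertices. Let $S'$ be the set of guards and reserve vertices in $S$, let $\lambda(v)$ denote the level of $v\in S'$, and put $\Lambda=\sum_{v\in S'}\lambda(v)$. Notice that $Z$, $\xx^\circ$ and $\Lambda$ do not depend on the new random choices.

\medskip
\noindent\textbf{Claim.} Almost surely, every $k$-set $S$ with $\Lambda>3k$ and $\xx^\circ$ regular is dominated by at least $k^2$ reserve vertices.
\medskip

Fix such a set and let $\lambda=\max(1,\lceil|Z|/t\rceil)$. Since $k\leq Lt$, we have $\lambda\in[L]$. As guards have level $3L$, we also have $k\lambda\leq k+L|Z|\leq k+\Lambda/3$, and therefore
\[
\sum_{v\in S'}(\lambda(v)-\lambda)\geq\Lambda-k\lambda\geq\tfrac23\Lambda-k\geq k.
\]
The sequence $\xx^\circ$ is regular and light, and $|Z|\leq\lambda t$. So Lemma~\ref{l:extension} applies to $(\xx^\circ,Z)$ and the reserve sort of level $\lambda$. Using $1+x\geq e^{x-x^2}$ for $|x|\leq\frac12$, we see that a reserve vertex of level $\lambda$ outside $S$ dominates $S$ with probability at least
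\[
\gamma2^{-k}\prod_{v\in S'}\bigl(1+\delta(\lambda(v)-\lambda)\bigr)\geq\gamma2^{-k}\exp\bigl(\delta k-9k\delta^2L^2\bigr)\geq\tfrac12\gamma k^32^{-k}.
\]
There are at least $2^{k-1}$ such vertices, and the corresponding events are independent. By~\eqref{eq:chernoff}, fewer than $k^2$ of them occur with probability at most $\exp(-\gamma k^3/32)$. As there are at most $2^{2k^2}$ sets $S$, the claim follows.

\medskip
Fix an outcome for which the conclusion of the claim holds, and let $S$ be any set of $k$ vertices.
\begin{enumerate}
\item If $\xx$ is irregular, then $S$ is dominated by at least $k^2$ guards, by Lemma~\ref{l:guards}.
\item If $\xx$ is regular and $\Lambda>3k$, then $\xx^\circ$ is regular too, and $S$ is dominated by at least $k^2$ reserve vertices, by the claim.
\item If $\xx$ is regular and $\Lambda\leq3k$, then $\xx$ is light and $|Z|\leq k/L\leq t$. So $(\xx,Z)$ is tame, and by Lemma~\ref{l:sample} it is dominated by the labels of at least $m$ main vertices. The cells of these labels do not occur in $\xx$, so these vertices lie outside $S$ and dominate $S$.
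\end{enumerate}
Since $m\leq k^2$, the tournament has property $S_{k,m}$. The last assertion of the theorem follows from $f(k)\leq f(k,\lceil k^{5/3+\varepsilon}\rceil)$, as $\varepsilon$ is arbitrary.
\end{proof}

\section{Further results for domination numbers}\label{s:further}

The \emph{domination number} of a tournament is the least size of a set $X$ such that every vertex outside $X$ is beaten by some member of $X$. A tournament has property $S_k$ exactly when its domination number exceeds $k$. Let $\operatorname{dom}(N)$ be the largest domination number of a tournament of order $N$. The bounds~\eqref{eq:old} give
\[
\log N-2\log\log N-O(1)\leq\operatorname{dom}(N)\leq\log N-\log\log N+O(1),
\]
and Theorem~\ref{t:main} improves the second-order term on the left.

\begin{Cor}
$\operatorname{dom}(N)\geq\log N-(\frac53+o(1))\log\log N$.
\end{Cor}

\begin{proof}
Fix $\varepsilon>0$ and let $k=\lfloor\log N-(\frac53+2\varepsilon)\log\log N\rfloor$. For large $N$, Theorem~\ref{t:main} gives $f(k)\leq k^{5/3+\varepsilon}2^k\leq N$. Adding a vertex that loses to all the others preserves property $S_k$, so there is a tournament of order exactly $N$ with this property.
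\end{proof}

\section{Final remarks}\label{s:final}

Our result is asymptotic. The constants in the proof are large, and it gives no improvement for small values of $k$.

The proof uses in an essential way that $S_k$ prescribes only wins. A guard behaves in the same way towards points with a common cell, and so it profits from the coincidences that obstruct the main vertices. This would be of no help if it had to beat one of those points and lose to another. For that reason the argument does not apply to the full extension axioms.

We close with some questions left open by this work:
\begin{enumerate}
\item Is $f(k)=k^{1+o(1)}2^k$? In the opposite direction, is $f(k)/(k2^k)$ unbounded?
\item How small can $m$ be, in terms of $k$, if $f(k,m)=O(m2^k)$?
\item Are there graphs or tournaments of order $o(k^22^k)$ that satisfy all the extension axioms over $k$ vertices?
\item Can tournaments with property $S_k$ and order $o(k^22^k)$ be constructed explicitly?
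\end{enumerate}

\begin{thebibliography}{99}

\bibitem{alon} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{bishnoi} A. Bishnoi, J. D'haeseleer, D. Gijswijt and A. Potukuchi, Blocking sets, minimal codes and trifferent codes, arXiv:2301.09457.

\bibitem{bloom} T. F. Bloom, Erd\H{o}s Problem 902, \texttt{www.erdosproblems.com/902}.

\bibitem{das} S. Das and T. M\'esz\'aros, A semi-random construction of small covering arrays, arXiv:1703.05252.

\bibitem{erdos} P. Erd\H{o}s, On a problem in graph theory, \emph{Math. Gaz.} 47 (1963), 220--223.

\bibitem{moser} P. Erd\H{o}s and L. Moser, A problem on tournaments, \emph{Canad. Math. Bull.} 7 (1964), 351--356.

\bibitem{fagin} R. Fagin, Probabilities on finite models, \emph{J. Symbolic Logic} 41 (1976), 50--58.

\bibitem{forbes} M. A. Forbes and V. Guruswami, Dimension expanders via rank condensers, in \emph{Proceedings of APPROX/RANDOM 2015}.

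\bibitem{graham} R. L. Graham and J. H. Spencer, A constructive solution to a tournament problem, \emph{Canad. Math. Bull.} 14 (1971), 45--48.

\bibitem{hjks} J. Hubi\v{c}ka, C. Jahel, M. Kone\v{c}n\'y and M. Sabok, Extension property for partial automorphisms of the $n$-partite and semigeneric tournaments, arXiv:2401.12153.

\bibitem{hkn} J. Hubi\v{c}ka, M. Kone\v{c}n\'y and J. Ne\v{s}et\v{r}il, All those EPPA classes (strengthenings of the Herwig--Lascar theorem), arXiv:1902.03855.

\bibitem{jeffries} J. Jeffries, Sch\"utte's property for sets of tournaments and an application to dice games, arXiv:2604.08790.

\bibitem{mcdiarmid} C. McDiarmid, Concentration, in \emph{Probabilistic Methods for Algorithmic Discrete Mathematics}, Springer, 1998, 195--248.

\bibitem{moon} J. W. Moon, \emph{Topics on Tournaments}, Holt, Rinehart and Winston, 1968.

\bibitem{reid} K. B. Reid, A. A. McRae, S. M. Hedetniemi and S. T. Hedetniemi, Domination and irredundance in tournaments, \emph{Australas. J. Combin.} 29 (2004), 157--172.

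\bibitem{schutte} K. Sch\"utte, Ein Beitrag zu einem Problem von gerichteten Graphen, \emph{Elem. Math.} 55 (2000), 63--66.

\bibitem{szekeres} E. Szekeres and G. Szekeres, On a problem of Sch\"utte and Erd\H{o}s, \emph{Math. Gaz.} 49 (1965), 290--293.

\end{thebibliography}

\end{document}
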